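\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[Smooth Levi decomposition by Picard iteration]
{Smooth Levi decomposition of Poisson structures by Picard iteration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Poisson structures, Lie algebroids, Levi decomposition, linearization}
\subjclass[2020]{53D17}

\begin{abstract}
We give a short proof of the smooth Levi decomposition theorem of Monnier and Zung \cite{MZ}, which contains Conn's linearization theorem \cite{Conn} as a special case. The proof consists of a contraction argument in the sup norm and one application of Moser's trick. It uses neither the Nash--Moser method nor the integration of Lie algebroids. It also gives better regularity: in any dimension, a Poisson structure of class $C^r$, $3\le r\le\infty$, has a Levi decomposition of class $C^{r-2}$. The corresponding theorem for Lie algebroids is proved in the same way.
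\end{abstract}

\maketitle

\section{Introduction}

When a Poisson structure vanishes at a point, the germs of functions vanishing there form an infinite-dimensional Lie algebra, and taking the differential maps it onto a finite-dimensional one. The Levi decomposition problem asks whether a semisimple subalgebra of this quotient can be lifted to an algebra of functions whose Hamiltonian vector fields are linear in suitable coordinates. The name comes from the Levi--Malcev theorem, which provides such lifts for extensions of finite-dimensional Lie algebras.

The problem was solved by Wade \cite{Wade} for formal Poisson structures and by Zung \cite{ZungLevi} for analytic ones. Monnier and Zung \cite{MZ} solved it for smooth structures and compact semisimple subalgebras, by extending the Nash--Moser argument of Conn \cite{Conn}. That method was developed further in \cite{MMZ,Marcut}. Crainic and Fernandes \cite{CF} found a geometric proof of Conn's theorem, based on the Banach manifold of cotangent paths, symplectic groupoids and the van Est theorem, and they asked for a geometric proof of the theorem of Monnier and Zung. As far as we know, that theorem has so far been proved only by the Nash--Moser method. Our purpose is to give an elementary proof.

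Let $\Pi$ be a Poisson structure near $0\in\R^n$ with $\Pi(0)=0$. Its linear part turns the space $\fl$ of linear functions into a Lie algebra. Let $\fg\subset\fl$ be a compact semisimple subalgebra. Take a basis $x_1,\dots,x_m$ of $\fg$ and a basis $y_1,\dots,y_{n-m}$ of a $\fg$-invariant complement, so that $[x_i,x_j]=\sum_k c_{ij}^kx_k$ and $[x_i,y_j]=\sum_k e_{ij}^ky_k$. A local \emph{$C^q$ Levi decomposition} of $\Pi$ with respect to $\fg$ is a system of $C^q$ coordinates $(\hat x,\hat y)$, agreeing with $(x,y)$ to first order at $0$, such that
\begin{equation}\label{eq:levi}
\{\hat x_i,\hat x_j\}=\sum_k c_{ij}^k\hat x_k,\qquad
\{\hat x_i,\hat y_j\}=\sum_k e_{ij}^k\hat y_k .
\end{equation}

\begin{thm}\label{thm:poisson}
Let $\Pi$ be a Poisson structure of class $C^r$, $3\le r\le\infty$, which is defined near $0\in\R^n$ and vanishes at $0$. Then $\Pi$ has a local $C^{r-2}$ Levi decomposition with respect to any compact semisimple subalgebra $\fg\subset\fl$.
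\end{thm}

Theorem 1.1 of \cite{MZ} gives a $C^q$ decomposition of a $C^{2q-1}$ structure for $l\le q\le\infty$, where $l$ depends on $n$. Since $2q-3\ge q$ for $q\ge3$, Theorem \ref{thm:poisson} implies that statement with $l=3$ for every $n$. The case $\fg=\fl$ is Conn's theorem.

The method also yields Theorem 1.2 of \cite{MZ}, and with it the linearization of Lie algebroids conjectured by Weinstein \cite{Weinstein}. We say that a Lie algebroid is $C^r$ if its structure functions in a local frame are $C^r$.

\begin{thm}\label{thm:algebroid}
Let $A$ be a Lie algebroid of class $C^r$, $3\le r\le\infty$, over $(\R^n,0)$, whose anchor $\#$ vanishes at $0$. Let $\fg$ be a compact semisimple subalgebra of the isotropy algebra $\fl=A_0$, and choose a basis $(x_i,y_j)$ of $\fl$ as above. Then there are local $C^r$ coordinates on the base, and a local $C^{r-1}$ frame $(s_i,v_j)$ of $A$ equal to $(x_i,y_j)$ at $0$, such that the vector fields $\#s_i$ are linear and
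\[
[s_i,s_j]=\sum_k c_{ij}^ks_k,\qquad [s_i,v_j]=\sum_k e_{ij}^kv_k .
\]
\end{thm}

The idea of the proof is to change the unknowns. Equations \eqref{eq:levi} are quadratic in the derivatives of $(\hat x,\hat y)$, taken in all directions, whereas their linearization controls only derivatives along the orbits of $\fg$. This is why a direct iteration loses derivatives. We first solve a weaker problem. In place of the $d\hat x_i$ we look for $1$-forms, \emph{not required to be closed}, together with a chart in which the associated vector fields are linear. Geometrically, we look for a morphism from the action Lie algebroid $\fg\ltimes\R^n$ to the cotangent algebroid of $\Pi$. The equations of such a morphism have the form $\delta u=N(u)$, where $\delta$ is a Chevalley--Eilenberg differential and \emph{$N$ contains no derivatives of $u$}. They can therefore be solved by Picard iteration. One gauge transformation then makes the $1$-forms exact.

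Several ingredients are borrowed. The morphism equations have the same form as the field equations of the Poisson sigma model \cite{BKS}. Making a system semilinear by solving for a parametrization instead of for coordinates goes back to Newlander and Nirenberg \cite{NN}. Solving a fixed point equation first, and removing the remainder by a Bianchi identity, is Kuranishi's device \cite{Kuranishi}. Homotopy operators with bounds in Sobolev norms are due to Conn \cite{Conn}. The integral formula we use for them adapts one that appears, for differential forms, in \cite{ZungNote,VV}. Those two papers also make a Poisson structure invariant under a given compact group action by averaging and Moser's trick, and our last step is a version of their argument. What we add is the construction of the action and of the $1$-forms by a contraction (Lemma \ref{lem:morphism}).

Section \ref{sec:homotopy} constructs the homotopy operators, and Section \ref{sec:tools} contains the fixed point lemma and Moser's trick. In Section \ref{sec:proof} we deduce Theorem \ref{thm:poisson} from two technical lemmas, whose proofs occupy Section \ref{sec:technical}. Section \ref{sec:algebroids} treats Lie algebroids. No result of \cite{Conn} or \cite{MZ} is used.

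\section{Homotopy operators}\label{sec:homotopy}

Let $G$ be the simply connected group of $\fg$, which is compact, and let $dg$ be its normalized Haar measure. It acts on $\fl$ by the adjoint action and on $V=\R^n=\fl^*$ by the coadjoint action. All finite-dimensional representations of $G$ are given invariant Euclidean norms. Let $B\subset V$ be the closed ball of radius $\rho$ about $0$. For $\xi\in\fg$, let $X_\xi$ be the linear vector field on $V$ with flow $\exp(-t\xi)$. Thus $X_\xi v=[\xi,v]$ for every linear function $v\in\fl$.

Let $W$ be a finite-dimensional representation of $G$. A \emph{$p$-cochain} with values in $W$ is a continuous map $c:B\to\wedge^p\fg^*\otimes W$. If $c$ is $C^k$, we put $\|c\|_k=\sup_B|D^kc|$, where $|D^kc|$ is the operator norm of the $k$-th derivative. The action
\[
(g\cdot c)(z)=g\cdot c(g^{-1}z)
\]
preserves each of these seminorms. On maps $f:B\to W$ its derivative is $f\mapsto X_\xi f+\xi\cdot f$. We write $\delta_W$ for the corresponding Chevalley--Eilenberg differential, and $\delta$ when $W=\R$ is trivial. It is defined on $C^1$ cochains, it commutes with $G$, and $\delta_W^2=0$ on $C^2$ cochains. When $W=\wedge^jV^*$, maps $B\to W$ are differential forms, and $\xi$ acts on them by the Lie derivative $\cL_{X_\xi}$.

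\begin{lem}\label{lem:homotopy}
For each $W$ there are a linear operator $h$ on cochains, lowering the degree by one, and a constant $K>0$ independent of $\rho$ and $k$, such that:
\begin{enumerate}
\item[(a)] $h$ preserves the class $C^k$, and $\|hc\|_k\le K\|c\|_k$, for all $k\ge0$;
\item[(b)] $\delta_Wh+h\delta_W=\Id$ on $C^1$ cochains of degrees $1$ and $2$;
\item[(c)] $h$ commutes with restriction to smaller balls and, on $C^1$ cochains with values in differential forms, with the exterior derivative $d$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\iota_\xi$ be contraction in $\wedge\fg^*$, and let $L_\xi$ be the generator of the action on cochains. Let $\delta_0$ be the differential of $\wedge\fg^*$ for trivial coefficients, applied pointwise. We use the standard formulas of Cartan and Koszul,
\begin{equation}\label{eq:cartan}
L_\xi=\delta_W\iota_\xi+\iota_\xi\delta_W,\qquad
\delta_W=\sum_i x_i^*\wedge L_{x_i}-\delta_0 ,
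\end{equation}
where $(x_i^*)$ is the basis dual to $(x_i)$.

The exponential maps some closed ball of $\fg$ onto $G$. Taking the lexicographically least preimage in that ball, we get a bounded measurable map $\ell:G\to\fg$ with $\exp\ell(g)=g$. Put
\[
Pc=\int_G g\cdot c\,dg,\qquad
Hc=-\int_G\int_0^1\exp(t\ell(g))\cdot\iota_{\ell(g)}c\;dt\,dg .
\]
Since $\frac{d}{dt}\exp(t\xi)\cdot c=\exp(t\xi)\cdot L_\xi c$, the first formula in \eqref{eq:cartan} gives
\[
\delta_WH+H\delta_W=\Id-P .
\]

By Whitehead's lemmas, $H^1(\fg,\R)=H^2(\fg,\R)=0$. So there is a linear map $\kappa$ of degree $-1$ on $\wedge\fg^*$ with $\delta_0\kappa+\kappa\delta_0=\Id$ in degrees $1$ and $2$. After averaging, we may assume that $\kappa$ commutes with $G$. By the second formula in \eqref{eq:cartan}, $\delta_W=-\delta_0$ on invariant cochains. Hence, in degrees $1$ and $2$,
\[
\delta_W\kappa P+\kappa P\delta_W=-(\delta_0\kappa+\kappa\delta_0)P=-P ,
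\]
and $h=H-\kappa P$ satisfies (b). The operator $h$ is obtained by integrating the action of $G$, composed with bounded constant linear maps of the factor $\wedge\fg^*$. This gives (a) and (c).
\end{proof}

\section{A fixed point lemma and Moser's trick}\label{sec:tools}

In the next lemma, $u$ is a finite list of cochains of degree $0$ or $1$, possibly with values in different representations. The operators $\delta_W$ and $h$ act on each entry, lists carry the maximum norm, and $K$ is the largest of the constants involved. Let $U$ and $U'$ be the finite-dimensional spaces in which $u$ and $\delta_Wu$ take their values. Given $N:B\times U\to U'$, we write $N(u)$ for the map $z\mapsto N(z,u(z))$.

\begin{lem}\label{lem:picard}
Let $u_0$ be smooth, with $\delta_Wu_0=0$ and $\|u_0\|_0\le s$. Let $N$ be of class $C^p$, $2\le p\le\infty$, near $B\times\{|u|\le2s\}$, and suppose that $N(z,0)=0$ and $|\partial_uN|\le1/(2K)$ on this set. Then
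\begin{equation}\label{eq:fixed}
u=u_0+hN(u)
\end{equation}
has a $C^p$ solution with $\|u\|_0\le2s$. If moreover $R=\delta_Wu-N(u)$ satisfies $|\delta_WR|\le|R|/(2K)$ on $B$, then $R=0$.
\end{lem}

\begin{proof}
The right side of \eqref{eq:fixed} maps the ball $\|u\|_0\le2s$ into itself and is $\frac12$-Lipschitz there. So the iterates $u_{j+1}=u_0+hN(u_j)$, which are $C^p$, converge uniformly to a solution.

Suppose that they converge in $C^{k-1}$, where $1\le k\le p$. By the chain rule,
\[
D^k\big(N(u_j)\big)=\partial_uN(z,u_j)\,D^ku_j+S_j ,
\]
where $S_j$ is a fixed continuous function of $z$ and of the derivatives of $u_j$ of order less than $k$. Both $S_j$ and $\partial_uN(z,u_j)$ converge uniformly. By Lemma \ref{lem:homotopy}(a), $\|u_{j+1}\|_k\le\frac12\|u_j\|_k+O(1)$, so $\|u_j\|_k$ is bounded. The same formula then gives
\[
\|u_{i+1}-u_{j+1}\|_k\le\tfrac12\|u_i-u_j\|_k+o(1)\qquad(i,j\to\infty).
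\]
The finite number $\limsup_{i,j\to\infty}\|u_i-u_j\|_k$ is thus at most half of itself, so it is zero and the iterates converge in $C^k$. By induction, $u$ is $C^p$ on $B$.

Finally, $\delta_WR=-\delta_WN(u)$. By \eqref{eq:fixed} and Lemma \ref{lem:homotopy}(b),
\[
R=\delta_WhN(u)-N(u)=-h\delta_WN(u)=h\delta_WR .
\]
Under the last hypothesis this gives $\|R\|_0\le\frac12\|R\|_0$.
\end{proof}

For a bivector field $\pi$ we put $\pi^\sharp\beta=\pi(\beta,\cdot)$, so that $\pi^\sharp df=\{f,\cdot\}$. The following lemma is Moser's trick for the gauge transformations of \cite{SW}. It is well known (see \cite{AM,VV}), and we include the proof because we need it in finite differentiability.

\begin{lem}\label{lem:moser}
Let $\pi$ be a Poisson structure and $\gamma$ a $1$-form, both vanishing at $0$. Suppose that $\pi$, $\gamma$ and $\omega=d\gamma$ are $C^k$, $1\le k\le\infty$. Then the formula
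\begin{equation}\label{eq:gauge}
\pi_t^\sharp\big(\beta-t\,i_{\pi^\sharp\beta}\,\omega\big)=\pi^\sharp\beta,\qquad 0\le t\le1,
\end{equation}
defines $C^k$ Poisson structures $\pi_t$ near $0$. There is a local $C^k$ diffeomorphism $\psi$, tangent to the identity at $0$, with $\psi^*\pi_1=\pi$.
\end{lem}

\begin{proof}
The map $A_t\beta=\beta-t\,i_{\pi^\sharp\beta}\omega$ is the identity at $0$, so it is invertible nearby. The tensor $\pi_t$ is skew because $\langle A_t\beta,\pi^\sharp\beta\rangle=0$.

A $C^1$ bivector field $\pi$ is Poisson if and only if
\[
[X,X']=\pi^\sharp(\cL_X\beta'-i_{X'}d\beta),\qquad X=\pi^\sharp\beta,\quad X'=\pi^\sharp\beta',
\]
for all $C^1$ forms $\beta,\beta'$. Indeed, the difference of the two sides is tensorial, and on coordinate differentials it is the Jacobiator. As $\omega$ is closed, $\cL_Xi_{X'}\omega-i_{X'}di_X\omega=i_{[X,X']}\omega$. Therefore
\[
\cL_XA_t\beta'-i_{X'}dA_t\beta=A_t(\cL_X\beta'-i_{X'}d\beta).
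\]
Applying $\pi_t^\sharp$ shows that $\pi_t$ satisfies the criterion.

Differentiating \eqref{eq:gauge} gives $\dot\pi_t(\beta,\beta')=-\omega(\pi_t^\sharp\beta,\pi_t^\sharp\beta')$. On the other hand, $Y_t=\pi_t^\sharp\gamma$ satisfies $(\cL_{Y_t}\pi_t)(\beta,\beta')=d\gamma(\pi_t^\sharp\beta,\pi_t^\sharp\beta')$. It suffices to check this for $\gamma=f\,dv$ with $v$ linear, and then both sides are the bivector $\pi_t^\sharp df\wedge\pi_t^\sharp dv$. So $\dot\pi_t+\cL_{Y_t}\pi_t=0$. The field $Y_t$ is $C^k$ and $O(|z|^2)$. Its flow $\psi_t$ therefore exists near $0$ for $0\le t\le1$, is $C^k$ and tangent to the identity, and satisfies $\psi_t^*\pi_t=\pi$. Take $\psi=\psi_1$.
\end{proof}

\section{Proof of Theorem \ref{thm:poisson}}\label{sec:proof}

Let $z^1,\dots,z^n$ be linear coordinates on $V$, that is, a basis of $\fl$. Put $\Pi^{ij}=\{z^i,z^j\}$ and $\lambda^{ij}_k=\partial_k\Pi^{ij}(0)$. From now on, repeated indices are summed. Scalar cochains form a graded commutative algebra under the product of $\wedge\fg^*$, which we write by juxtaposition, and $\delta$ is a derivation of this algebra. Define constant $1$-cochains $\theta_i$ by $\xi=\theta_i(\xi)z^i$ for $\xi\in\fg$. Then
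\begin{equation}\label{eq:model}
\delta z^j=\lambda^{ij}_lz^l\,\theta_i,\qquad
\delta\theta_k=-\tfrac12\lambda^{ij}_k\,\theta_i\theta_j .
\end{equation}
The first technical lemma says that these equations can still be solved when the linear part of $\Pi$ is replaced by $\Pi$ itself.

\begin{lem}\label{lem:morphism}
Suppose that the second derivatives of $\Pi$ at $0$ are smaller than a certain positive constant, which depends only on the linear data above. Then, on a small ball $B$, there are a map $\phi=(\phi^j):B\to V$ and scalar $1$-cochains $a_i$, all of class $C^{r-1}$, such that $\phi(z)=z+O(|z|^2)$, $a_i(0)=\theta_i$, and
\begin{equation}\label{eq:morphism}
\delta\phi^j=\Pi^{ij}(\phi)\,a_i,\qquad
\delta a_k=-\tfrac12\,\partial_k\Pi^{ij}(\phi)\,a_ia_j .
\end{equation}
\end{lem}

The map $\phi$ is a local diffeomorphism. Put
\[
\pi=\phi^*\Pi,\qquad \alpha_\xi=a_i(\xi)\,d\phi^i\quad(\xi\in\fg).
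\]
Then $\pi$ is a $C^{r-2}$ Poisson structure near $0$. The first equation in \eqref{eq:morphism} reads $X_\xi\phi^j=\pi(\alpha_\xi,d\phi^j)$, that is,
\begin{equation}\label{eq:anchor}
\pi^\sharp\alpha_\xi=X_\xi .
\end{equation}
The second technical lemma measures how far the forms $\alpha_\xi$ are from being exact.

\begin{lem}\label{lem:exact}
There are a $1$-form $\gamma$ vanishing at $0$, with $\gamma$ and $\omega=d\gamma$ of class $C^{r-2}$, and $C^{r-1}$ functions $\mu_\xi=\xi+O(|z|^2)$, linear in $\xi\in\fg$, such that
\begin{equation}\label{eq:exact}
\alpha_\xi-i_{X_\xi}\omega=d\mu_\xi .
\end{equation}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
The Poisson structure $\varepsilon^{-1}\Pi^{ij}(\varepsilon z)$ has the same linear part as $\Pi$, and its second derivatives at $0$ are those of $\Pi$ multiplied by $\varepsilon$. If $f=(\hat x,\hat y)$ is a Levi decomposition for it, then $\varepsilon f(z/\varepsilon)$ is one for $\Pi$. So we may assume that Lemma \ref{lem:morphism} applies.

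Apply Lemma \ref{lem:moser} to $\pi$ and to the form $\gamma$ of Lemma \ref{lem:exact}. We obtain a Poisson structure $\pi_1$ with $\Pi=(\psi\circ\phi^{-1})^*\pi_1$. By \eqref{eq:gauge}, \eqref{eq:anchor} and \eqref{eq:exact},
\[
\pi_1^\sharp d\mu_\xi=X_\xi .
\]
The linear fields $X_\xi$ are thus Hamiltonian for $\pi_1$, so $G$ preserves $\pi_1$ on a small ball. It follows that each function $g\cdot\mu_{g^{-1}\cdot\xi}$ also has Hamiltonian vector field $X_\xi$ and equals $\xi+O(|z|^2)$. The same is true of the average
\[
\bar\mu_\xi=\int_G g\cdot\mu_{g^{-1}\cdot\xi}\,dg ,
\]
which in addition depends equivariantly on $\xi$. For the bracket of $\pi_1$ we therefore have
\[
\{\bar\mu_{x_i},\bar\mu_{x_j}\}_1=X_{x_i}\bar\mu_{x_j}=\bar\mu_{[x_i,x_j]},\qquad
\{\bar\mu_{x_i},y_j\}_1=X_{x_i}y_j=[x_i,y_j].
\]
So the coordinates $(\bar\mu_{x_i},y_j)$ satisfy \eqref{eq:levi} for $\pi_1$. Composing them with $\psi\circ\phi^{-1}$, which is $C^{r-2}$ and tangent to the identity, gives the required coordinates for $\Pi$.
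\end{proof}

\section{Proof of the technical lemmas}\label{sec:technical}

\begin{proof}[Proof of Lemma \ref{lem:morphism}]
For arbitrary $\phi$ and $a$ of class $C^2$, define the error terms
\[
E^j=\delta\phi^j-\Pi^{ij}(\phi)a_i,\qquad
F_k=\delta a_k+\tfrac12\partial_k\Pi^{ij}(\phi)a_ia_j .
\]
We regard $\phi$ and $E$ as cochains with values in $V$, and $b=a-\theta$ and $F$ as cochains with values in $\fl$. The differentials for these two representations are
\[
(\delta_Vc)^j=\delta c^j-\lambda^{ij}_l\theta_ic^l,\qquad
(\delta_\fl c)_k=\delta c_k+\lambda^{ij}_k\theta_ic_j .
\]
Put $u=(\phi,b)$, $R=(E,F)$ and $\delta_W=(\delta_V,\delta_\fl)$.

\emph{The equation.} Write $\Pi^{ij}=\lambda^{ij}_lz^l+Q^{ij}$. Using \eqref{eq:model}, we get $R=\delta_Wu-N(u)$, where $N=(N_1,N_2)$ is given by
\[
N_1^j=\lambda^{ij}_l\phi^lb_i+Q^{ij}(\phi)a_i,\qquad
(N_2)_k=-\tfrac12\lambda^{ij}_kb_ib_j-\tfrac12\partial_kQ^{ij}(\phi)a_ia_j .
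\]
Thus $N$ is a $C^{r-1}$ function of the value of $u$ alone, with $N(0)=0$ and $N_1=O(|u|^2)$. Its derivative $N'(0)$ has only one nonzero block, namely
\[
\phi\mapsto-\tfrac12\partial_k\partial_l\Pi^{ij}(0)\,\phi^l\,\theta_i\theta_j .
\]

\emph{The Bianchi identity.} Below, $\Pi$ and its derivatives are evaluated at $\phi$. Since $\delta^2=0$,
\begin{align*}
\delta E^j&=-\partial_l\Pi^{ij}\,(\delta\phi^l)\,a_i-\Pi^{ij}\,\delta a_i,\\
\delta F_k&=\tfrac12\partial_k\partial_l\Pi^{ij}\,(\delta\phi^l)\,a_ia_j-\partial_k\Pi^{ij}\,a_i\,\delta a_j .
\end{align*}
Substitute $\delta\phi^l=E^l+\Pi^{pl}a_p$ and $\delta a_l=F_l-\frac12\partial_l\Pi^{ij}a_ia_j$. If $J^{pij}$ denotes the cyclic sum of $\Pi^{pl}\partial_l\Pi^{ij}$ over $(p,i,j)$, the result is
\begin{align*}
\delta E^j&=\partial_l\Pi^{ij}\,a_iE^l-\Pi^{ij}F_i-\tfrac12J^{pij}a_pa_i,\\
\delta F_k&=\tfrac12\partial_k\partial_l\Pi^{ij}\,a_ia_jE^l-\partial_k\Pi^{ij}\,a_iF_j+\tfrac16\partial_kJ^{pij}\,a_pa_ia_j .
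\end{align*}
The Jacobi identity says that $J=0$. Hence
\begin{align*}
(\delta_VE)^j&=(\partial_l\Pi^{ij}a_i-\lambda^{ij}_l\theta_i)E^l-\Pi^{ij}F_i,\\
(\delta_\fl F)_k&=\tfrac12\partial_k\partial_l\Pi^{ij}\,a_ia_jE^l-(\partial_k\Pi^{ij}a_i-\lambda^{ij}_k\theta_i)F_j .
\end{align*}
In other words, $\delta_WR=M(u)R$, where $M$ is a continuous matrix function of the value of $u$. The only nonzero block of $M(0)$ is $E\mapsto\frac12\partial_k\partial_l\Pi^{ij}(0)\theta_i\theta_jE^l$.

\emph{Solution.} If the second derivatives of $\Pi$ at $0$ are small enough, then $|N'(0)|$ and $|M(0)|$ are less than $1/(2K)$. Choose $\rho$ so that the same bounds hold for $N'(u)$ and $M(u)$ when $|u|\le2\rho$; recall that $K$ does not depend on $\rho$. Take $u_0(z)=(z,0)$, which satisfies $\delta_Wu_0=0$ by \eqref{eq:model}. Lemma \ref{lem:picard}, with $s=\rho$, gives a $C^{r-1}$ solution of $u=u_0+hN(u)$ with $R=0$. This is \eqref{eq:morphism}.

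Restricting the fixed point equation to a ball of radius $\rho'\le\rho$, we find $\sup|u|\le\rho'+\frac12\sup|u|$ on that ball. So $|u(z)|\le2|z|$. It follows that $a(0)=\theta$ and that $\phi-z=hN_1(u)=O(|z|^2)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:exact}]
We regard $\alpha=a_k\,d\phi^k$ as a $1$-cochain with values in $1$-forms. Both $\alpha$ and $d\alpha=da_k\wedge d\phi^k$ are $C^{r-2}$. Here $d$ acts only on the coefficients of a cochain, so it commutes with the Chevalley--Eilenberg differential. Put $p^{ij}=\Pi^{ij}(\phi)$. By \eqref{eq:morphism},
\begin{align*}
\delta_{V^*}\alpha&=(\delta a_k)\,d\phi^k-a_j\,d(\delta\phi^j)
=-\tfrac12\,dp^{ij}\,a_ia_j-a_j\,d(p^{ij}a_i)\\
&=\tfrac12\,dp^{ij}\,a_ia_j+p^{ij}(da_i)\,a_j=d\sigma,
\qquad\text{where }\sigma=\tfrac12p^{ij}a_ia_j .
\end{align*}
Let $\gamma=h\alpha$. By Lemma \ref{lem:homotopy}, $\gamma$ and $\omega=d\gamma=h(d\alpha)$ are $C^{r-2}$, and $\alpha=\delta_{V^*}\gamma+d(h\sigma)$. Evaluating on $\xi$, we get
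\[
\alpha_\xi=\cL_{X_\xi}\gamma+d\big((h\sigma)(\xi)\big)=i_{X_\xi}\omega+d\mu_\xi,
\qquad \mu_\xi=\gamma(X_\xi)+(h\sigma)(\xi).
\]
This is \eqref{eq:exact}. It shows that $d\mu_\xi$ is $C^{r-2}$, so that $\mu_\xi$ is $C^{r-1}$, and that $d\mu_\xi(0)=\alpha_\xi(0)=d\xi$. Finally, subtract from $\mu_\xi$ the constant $\mu_\xi(0)$, and from $\gamma$ the constant form $\gamma(0)$. Neither change affects \eqref{eq:exact}.
\end{proof}

\section{The case of Lie algebroids}\label{sec:algebroids}

We now prove Theorem \ref{thm:algebroid}. No gauge transformation is needed, and the proof consists of two applications of Lemma \ref{lem:picard}. In this section, Greek indices label a local frame $(e^\alpha)$ of $A$, which identifies each fiber with $\fl$. Write
\[
\#e^\alpha=\tau^{\alpha j}\partial_j,\qquad [e^\alpha,e^\beta]=C^{\alpha\beta}_\gamma e^\gamma,\qquad \xi=\theta_\alpha(\xi)e^\alpha(0).
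\]
The linear parts $X_\xi$ of the vector fields $\theta_\alpha(\xi)\#e^\alpha$ come from a representation of $G$ on $V=\R^n$. Lemmas \ref{lem:homotopy} and \ref{lem:picard} use nothing else about $V$.

\emph{The Levi factor.} Repeat the proof of Lemma \ref{lem:morphism} with $\tau$ in place of $\Pi$ and $C_\gamma$ in place of $\partial_k\Pi$. The error terms are
\[
E^j=\delta\phi^j-\tau^{\alpha j}(\phi)a_\alpha,\qquad
F_\gamma=\delta a_\gamma+\tfrac12C^{\alpha\beta}_\gamma(\phi)a_\alpha a_\beta ,
\]
and the same substitution gives
\begin{align*}
\delta E^j&=\partial_l\tau^{\alpha j}a_\alpha E^l-\tau^{\alpha j}F_\alpha
-\big(\tau^{\alpha l}\partial_l\tau^{\beta j}-\tfrac12C^{\alpha\beta}_\gamma\tau^{\gamma j}\big)a_\alpha a_\beta,\\
\delta F_\gamma&=\tfrac12\partial_lC^{\alpha\beta}_\gamma a_\alpha a_\beta E^l-C^{\alpha\beta}_\gamma a_\alpha F_\beta
+\tfrac12\big(\tau^{\nu l}\partial_lC^{\alpha\beta}_\gamma+C^{\nu\zeta}_\gamma C^{\alpha\beta}_\zeta\big)a_\nu a_\alpha a_\beta .
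\end{align*}
The last term of the first line vanishes because the anchor preserves brackets. The last term of the second line vanishes by the Jacobi identity. The map $N$ is now $C^r$, and $N'(0)$ and $M(0)$ depend linearly on the numbers $\partial_lC^{\alpha\beta}_\gamma(0)$, which a homothety of the base makes small. We thus obtain $C^r$ solutions of $E=F=0$, with $\phi(z)=z+O(|z|^2)$ and $a(0)=\theta$.

Take $\phi^{-1}$ as the new coordinate system, and put $s_\xi=(a_\alpha(\xi)\circ\phi^{-1})e^\alpha$. Then $s_\xi(0)=\xi$, and the equations $E=0$ and $F=0$ become
\[
\#s_\xi=X_\xi,\qquad [s_\xi,s_\eta]=s_{[\xi,\eta]} .
\]

\emph{The remaining sections.} For a section $v:B\to\fl$ we have
\[
[s_\xi,v]=X_\xi v+\mathrm{ad}_\xi v+\Gamma(\xi)v ,
\]
where $\Gamma$ is a $C^{r-1}$ $1$-cochain with values in $W=\mathrm{End}(\fl)$ which vanishes at $0$. The Jacobi identity gives $\delta_W\Gamma=-\Gamma\Gamma$. For any $C^2$ map $T:B\to W$, the error $R=\delta_WT+\Gamma T$ therefore satisfies $\delta_WR=-\Gamma R$. On a small ball, Lemma \ref{lem:picard} applies with $u_0=\Id$ and $N(z,T)=-\Gamma(z)T$. It yields a $C^{r-1}$ map $T$ with $T(0)=\Id$ and $\delta_WT+\Gamma T=0$. This equation means that $[s_\xi,Tv]=T[\xi,v]$ for every $v\in\fl$. The sections $s_i=s_{x_i}$ and $v_j=Ty_j$ form the required frame. \qed

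\end{document}
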